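# Malcev's theorem fails for Cremona groups of rank at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any field, the three birational maps $(y,z,x)$, $(x,y,xz)$ and $(x,y,z+1)$ generate an infinite group with no nontrivial finite quotient. This group is not even locally embeddable into finite groups. This answers questions of Cantat and Cornulier in every dimension $n\ge3$.

The plane behaves differently. We show that the plane Cremona group over $\overline{\mathbb F}_p$ is an increasing union of finitely generated relatively hyperbolic groups, with Jonquières and Halphen groups as peripheral subgroups. It follows that, over any field, the Cremona group of rank $n$ is locally embeddable into hyperbolic groups if and only if $n\le 2$.

## 1. Introduction

Let $\mathrm{Cr}_n(k)=\mathrm{Bir}(\mathbb P^n_k)$. A guiding problem is to understand how closely its finitely generated subgroups resemble linear groups. The length of Blanc and Furter [BF] is one tool for this in the plane, where they use it to identify the distorted elements.

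Two basic facts about a finitely generated linear group are that it is residually finite (Malcev) and, in characteristic zero, virtually torsion-free (Selberg).

Call a group $G$ *approximable* by a class of groups if every finite subset $S\subset G$ admits an injective map $\phi$ to a group of the class with $\phi(ab)=\phi(a)\phi(b)$ whenever $a,b,ab\in S$. This is also called local embeddability. Residually finite groups are approximable by finite groups.

The following questions are stated in [Co1, §1] and [Co2, §1]. The first is due to Cantat, who asked it for the plane in [Ca].

1. Is every finitely generated subgroup of $\mathrm{Cr}_n(k)$ residually finite?
2. Is $\mathrm{Cr}_n(k)$ approximable by finite groups?
3. Does some Cremona group contain an infinite finitely generated group all of whose linear representations, over all fields, have finite image?

### Previous results

- Bass and Lubotzky [BL] proved that finitely generated groups of *regular* automorphisms of a variety are residually finite, and virtually torsion-free in characteristic zero. This extends to birational actions of groups with property FW, because these can be regularized [Co3].
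- Cornulier [Co1] proved that all Cremona groups are sofic, a weakening of the property in Question 2. He also found nonlinear finitely generated subgroups of $\mathrm{Cr}_2(\mathbb C)$ [Co2].
- Urech [Ur] proved that finitely generated simple subgroups of $\mathrm{Cr}_2(k)$ are finite.

To my knowledge, Questions 1 and 2 were open for every $n\ge2$, and Question 3 was open.

### New results

**Theorem A.** *Let $k$ be any field, and let $\Gamma\subset\mathrm{Cr}_3(k)$ be generated by*
$$\rho=(y,z,x),\qquad d=(x,y,xz),\qquad t=(x,y,z+1).$$
*There are a finitely presented group $\Pi$, independent of $k$, and a surjection $\Pi\to\Gamma$ with the following property. If $H$ is a group whose abelian subgroups are all finitely generated, then every homomorphism $\Pi\to H$ is trivial.*

The hypothesis on $H$ holds for finite groups and for word-hyperbolic groups.

**Corollary 1.1.** *Let $k$ be any field and $n\ge3$.*

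1. *The infinite finitely generated subgroup $\Gamma\subset\mathrm{Cr}_n(k)$ has no proper subgroup of finite index. It is neither residually finite nor virtually torsion-free.*
2. *$\mathrm{Cr}_n(k)$ is not approximable by finite groups, nor by hyperbolic groups.*
3. *Every finite-dimensional linear representation of $\Gamma$ over any field is trivial. So is every action of $\Gamma$ by automorphisms on any variety.*

Thus Questions 1 and 2 have negative answers for all $n\ge3$ and all fields, and Question 3 has a positive answer.

The second result is a structure theorem for the plane. A birational map between smooth projective surfaces over $\mathbb F_q$ is *split* if it is a composition of $\mathbb F_q$-isomorphisms, blow-ups of $\mathbb F_q$-points, and their inverses. Let $G_q$ be the group of split birational self-maps of $\mathbb P^2$. By Zariski's factorization theorem,
$$\mathrm{Cr}_2(\overline{\mathbb F}_p)=\bigcup_{m\ge 1} G_{p^{m!}}.$$

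**Theorem B.** *The group $G_q$ is finitely generated. It is hyperbolic relative to a finite family consisting of:*

- *the Jonquières group $J_q=\mathrm{PGL}_2\big(\mathbb F_q[x,(x^q-x)^{-1}]\big)\rtimes \mathrm{PGL}_2(\mathbb F_q)$;*
- *groups $\mathrm{Aut}(S)$, where $S$ is a rational surface over $\mathbb F_q$ with $-K_S$ nef and $K_S^2=0$. Each of these is virtually $\mathbb Z^r$ with $1\le r\le 8$.*

The closest earlier result is due to Lonjou [Lo2]. Over an algebraically closed field, she proved that the graph measuring the Blanc–Furter length is not hyperbolic. She also proved that it becomes hyperbolic after adding edges for the maps with at most nine base points in almost general position.

That is a weak form of relative hyperbolicity. The strong form in Theorem B is the one that permits Dehn filling. It fails over infinite fields, because two Jonquières groups can share the infinite subgroup $\mathrm{PGL}_2(k)^2$. Nevertheless, Theorem B has a consequence over every field.

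**Theorem C.** *Let $k$ be any field, $\Delta\subset\mathrm{Cr}_2(k)$ a finitely generated subgroup, and $S\subset\Delta$ a finite set. Some homomorphism from $\Delta$ to a word-hyperbolic group is injective on $S$.*

Theorems A and C together give a sharp dichotomy.

**Corollary 1.2.** *For every field $k$, the group $\mathrm{Cr}_n(k)$ is approximable by hyperbolic groups if and only if $n\le2$. Every homomorphism $\Pi\to\mathrm{Cr}_2(k)$ is trivial.*

I do not settle Questions 1 and 2 for $n=2$. Remark 4.2 explains why that case is of a different nature. Section 5 adds a short complement on the dynamical length of [BF].

## 2. Dimension three

The idea is the following. The multiplicative group of a finite field is cyclic. Hence every point of the two-dimensional torus over a finite field lies on a curve $x^ay^b=1$ with $\gcd(a,b)=1$. Inverting the equations of all these curves gives a ring with no finite quotient. The curves form a single orbit under $\mathrm{SL}_2(\mathbb Z)$, so finitely many birational maps suffice to produce this ring as a group of translations in a third variable.

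### 2.1. A lemma on Laurent polynomials

For a row vector $v=(a,b)\in\mathbb Z^2$, write $x^v=x^ay^b$. Put $e=(1,0)$ and $L=\mathbb Z[x^{\pm1},y^{\pm1}]$.

**Lemma 2.1.** *Let $I\subset L$ be an ideal invariant under the automorphisms $x^v\mapsto x^{vB}$, for $B\in\mathrm{SL}_2(\mathbb Z)$. If $x-1$ is invertible modulo $I$, then $I=L$.*

*Proof.* Every primitive vector has the form $eB$. So $x^v-1$ is invertible modulo $I$ for every primitive $v$.

Suppose $I\ne L$, and choose a maximal ideal containing $I$. Its residue field $E$ is a finitely generated ring, hence finite. Since $E^*$ is cyclic, the homomorphism $\mathbb Z^2\to E^*$, $v\mapsto x^v$, factors through a homomorphism $\mathbb Z^2\to\mathbb Z$. The kernel of the latter contains a primitive vector $v$. Then $x^v-1$ vanishes in $E$, a contradiction. ∎

### 2.2. The group $\Pi$

Products of maps denote composition. Embed $\mathrm{SL}_3(\mathbb Z)$ in $\mathrm{Cr}_3(k)$ as the group of monomial maps, and embed $\mathrm{SL}_2(\mathbb Z)$ as the subgroup acting only on $(x,y)$.

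The map $\rho$ is an even permutation matrix and $d$ is an elementary matrix. Conjugating $d$ by powers of $\rho$ and taking commutators gives all six elementary matrices. Hence $\Gamma=\langle\mathrm{SL}_3(\mathbb Z),t\rangle$, and the conjugates of $d$ generate $\mathrm{SL}_3(\mathbb Z)$.

In $\mathrm{SL}_3(\mathbb Z)$, put $d_v=(x,y,x^vz)$, so that $d=d_e$. Put also $\iota=(x^{-1},y^{-1},z)$. Then
$$d_vd_w=d_{v+w},\qquad B^{-1}d_vB=d_{vB}\quad(B\in\mathrm{SL}_2(\mathbb Z)),\qquad \iota^{-1}d\,\iota=d^{-1}.$$

In the free product $\mathrm{SL}_3(\mathbb Z)*\langle t\rangle$, with $\langle t\rangle$ infinite cyclic, define
$$u=\rho^{-1}t\rho,\qquad s=udu^{-1},\qquad s'=u^{-1}du.$$
Let $\Pi$ be the quotient of this free product by the following relations:

- **(R1)** $t$ commutes with the two elementary generators of $\mathrm{SL}_2(\mathbb Z)$;
- **(R2)** $s$ commutes with $d_{(1,0)}$ and $d_{(0,1)}$;
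- **(R3)** $t$ commutes with $dtd^{-1}$;
- **(R4)** $sts^{-1}=dtd^{-1}t^{-1}$;
- **(R5)** $\iota^{-1}s'\iota=s'd^{-1}$.

Since $\mathrm{SL}_3(\mathbb Z)$ is finitely presented, so is $\Pi$.

In $\Gamma$ we have
$$u=(x+1,y,z),\qquad dtd^{-1}=(x,y,z+x),$$
$$s=(x,y,(x-1)z),\qquad s'=(x,y,(x+1)z).$$
Relations (R1)–(R3) are then clear. Both sides of (R4) equal $(x,y,z+x-1)$. Both sides of (R5) equal $(x,y,(1+x^{-1})z)$. So $\Pi$ surjects onto $\Gamma$, in every characteristic.

In $\Pi$, put $t_v=d_vtd_v^{-1}$. Relations (R1), (R2) and (R4) give
$$d_wt_vd_w^{-1}=t_{v+w},\qquad B^{-1}t_vB=t_{vB},\qquad st_vs^{-1}=t_{v+e}\,t_v^{-1}.\tag{2.1}$$

**Lemma 2.2.** *The elements $t_v$, $v\in\mathbb Z^2$, commute pairwise in $\Pi$.*

*Proof.* The first step is Baumslag's argument [Ba]. Write $t_i=t_{ie}$ for $i\in\mathbb Z$. We show by induction on $m\ge1$ that $t_i$ and $t_j$ commute whenever $|i-j|\le m$. The case $m=1$ follows from (R3) by conjugating by powers of $d$.

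Assume the statement for $m$. Conjugating $[t_0,t_m]=1$ by $s$ shows that $t_1t_0^{-1}$ commutes with $t_{m+1}t_m^{-1}$. The element $t_1$ commutes with $t_{m+1}$ and $t_m$, so $t_0$ commutes with $t_{m+1}t_m^{-1}$. Since $t_0$ commutes with $t_m$, it commutes with $t_{m+1}$. Conjugating by powers of $d$ completes the induction.

Every $v\in\mathbb Z^2$ has the form $(ie)B$ with $B\in \mathrm{SL}_2(\mathbb Z)$. By (2.1), $t_0$ therefore commutes with every $t_v$. Conjugating by the $d_w$ finishes the proof. ∎

### 2.3. Proof of Theorem A

Let $\Pi\to H$ be a homomorphism, where all abelian subgroups of $H$ are finitely generated. We use the same letters for the images in $H$.

Let $M\subset H$ be generated by the $t_v$. By Lemma 2.2, $M$ is abelian, so $x^v\mapsto t_v$ defines a surjective homomorphism $(L,+)\to M$. Let $I$ be its kernel.

The first two formulas of (2.1) show that $I$ is an $\mathrm{SL}_2(\mathbb Z)$-invariant ideal. The third shows that $sMs^{-1}\subset M$, and that conjugation by $s$ acts on $M=L/I$ as multiplication by $x-1$.

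The union of the chain
$$M\subset s^{-1}Ms\subset s^{-2}Ms^2\subset\cdots$$
is abelian, hence finitely generated. So the chain stabilizes, which gives $sMs^{-1}=M$. Thus multiplication by $x-1$ is surjective on $L/I$, and $x-1$ is invertible modulo $I$. By Lemma 2.1, $M$ is trivial. In particular $t=1$ in $H$.

It follows that $u=1$ and $s'=d$. Relation (R5) now reads $d^{-1}=1$. The conjugates of $d$ generate $\mathrm{SL}_3(\mathbb Z)$, so the homomorphism is trivial. ∎

*Proof of Corollary 1.1.* Embed $\mathrm{Cr}_3(k)$ in $\mathrm{Cr}_n(k)$ by fixing the remaining coordinates.

(1) By Theorem A, $\Gamma$ has no nontrivial finite quotient. It contains $\mathrm{SL}_3(\mathbb Z)$, so it is infinite and has torsion.

(2) Fix a finite presentation of $\Pi$ with $t$ among the generators. Let $S\subset\Gamma$ consist of $1$ and the images of the generators, of their inverses, and of all initial subwords of the relators. An injective partially multiplicative map $S\to H$ defines a homomorphism $\Pi\to H$ that does not kill $t$. By Theorem A, $H$ is neither finite nor hyperbolic.

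(3) By Malcev's theorem or by [BL], the image of $\Gamma$ is residually finite. By (1) it is trivial. ∎

## 3. The plane over a finite field

Put $\mathbb F=\mathbb F_q$ and $G=G_q$. Picard groups and nefness are taken over $\overline{\mathbb F}$. We use the Picard–Manin space as in [BF, §2] and [Ca].

Two ideas come from earlier work. The tree of rational infinitely near points was used by Genevois, Lonjou and Urech [GLU]. The two kinds of cusp below are those that appear in Lonjou's Voronoi tessellation [Lo1].

### 3.1. A proper hyperbolic space

A *model* is a surface $Y$ with a split birational map $Y\dashrightarrow\mathbb P^2$. The group $G$ acts on models. Two models with $\mathbb F$-isomorphic underlying surfaces lie in the same orbit, up to isomorphism of models.

Let $\mathcal B(Y)$ be the following forest. Its vertices of level 1 are the points of $Y(\mathbb F)$. The children of a vertex $p$ are the $q+1$ rational points on the exceptional curve of the blow-up of $p$. Each level is finite.

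Inside the Picard–Manin space of $\mathbb P^2_{\overline{\mathbb F}}$, put
$$Z=\mathrm{Pic}(Y)\oplus\bigoplus_{p\in\mathcal B(Y)}\mathbb Z e_p,$$
where $e_p$ is the total transform of the exceptional curve over $p$. The sum is orthogonal and $e_p^2=-1$.

Blowing up an $\mathbb F$-point does not change $Z$. So $Z$ is independent of the model, and $G$ acts on it. The action preserves the intersection form, nefness, and the anticanonical linear form $\kappa$. If $c=c_Y-\sum m_pe_p$ with $c_Y\in\mathrm{Pic}(Y)\otimes\mathbb R$, then
$$\kappa(c)=-K_Y\cdot c_Y-\sum m_p.$$
If $c$ is nef, then $c_Y$ is nef. In that case also
$$m_p\ge m_{p'}\ge0\quad\text{whenever $p'$ is a child of $p$},\tag{3.1}$$
because $e_{p'}$ and $e_p-e_{p'}$ are effective.

All base points of a split map between models are rational. Indeed, the pull-back of a very ample class lies in $Z$, and it has positive multiplicity at each base point.

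Let $e_0$ be the class of a line in the standard plane. Complete $Z\otimes\mathbb R$ for the norm $\|ae_0-\sum m_pe_p\|^2=a^2+\sum m_p^2$. Put
$$\mathbb H=\{c: c^2=1,\ c\cdot e_0>0\},\qquad \cosh\operatorname{dist}(c,c')=c\cdot c'.$$
This is a complete real hyperbolic space. Its topology is the norm topology, and $G$ acts on it by isometries.

We use two standard inequalities. For $c,c'\in\mathbb H$ and nonzero isotropic vectors $\xi,\xi'$ of the positive cone,
$$c'\cdot\xi\le \exp(\operatorname{dist}(c,c'))\,(c\cdot\xi),\qquad 0\le\xi\cdot\xi'\le2(c\cdot\xi)(c\cdot\xi').\tag{3.2}$$
Moreover, $\xi\cdot\xi'=0$ only if $\xi$ and $\xi'$ are proportional. All of this follows from the Cauchy–Schwarz inequality in $c^\perp$.

Let $C\subset\mathbb H$ be the set of points that are nonnegative combinations of finitely many classes $ge_0$, with $g\in G$. It is convex and $G$-invariant. Each $c\in C$ is nef and satisfies $\kappa(c)\ge0$. Let $X$ be the closure of $C$. It is a complete $\mathrm{CAT}(-1)$ space.

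**Lemma 3.1.** *Closed balls in $X$ are compact. For each $R$, only finitely many $g\in G$ satisfy $\operatorname{dist}(e_0,ge_0)\le R$.*

*Proof.* Let $c=ae_0-\sum m_pe_p\in C$ with $a\le D$. Then $\sum m_p\le3D$. By (3.1), a point of level at least $j$ has $m_p\le3D/j$. Therefore
$$\sum_{\operatorname{level}(p)\ge j}m_p^2\le 9D^2/j.$$
Each level is finite, so these classes form a relatively compact set. This proves the first assertion.

The second holds because $e_0\cdot ge_0=\deg g$, and there are finitely many maps of bounded degree over $\mathbb F$. ∎

### 3.2. Cusps

A *ruling* is the fibre class of a $\mathbb P^1$-bundle structure on a model isomorphic to a Hirzebruch surface $\Sigma_n$. A *Halphen class* is a class $-K_S$, where $S$ is a model with $-K_S$ nef and $K_S^2=0$. A *cusp* is a class of either kind.

Cusps are nef and isotropic. They are primitive in $Z$, since they have degree one on a section or on a $(-1)$-curve. For a cusp $\xi$, define the open horoball
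$$U_\xi=\{c\in\mathbb H:c\cdot\xi<1/2\}.$$

**Lemma 3.2.** *The closures of the $U_\xi$ are pairwise disjoint. For a bounded set $K\subset\mathbb H$ and $A>0$, only finitely many cusps satisfy $c\cdot\xi\le A$ for some $c\in K$.*

*Proof.* Distinct cusps are integral and not proportional, so $\xi\cdot\xi'\ge1$. The first assertion follows from (3.2).

For the second, write $\xi=ae_0-\sum m_pe_p$. By (3.2), $a$ is bounded. The $m_p$ are integers with $\sum m_p^2=a^2$. By (3.1), they vanish at levels greater than $a^2$. This leaves finitely many possibilities. ∎

### 3.3. Cocompactness outside the cusps

We first put each class of $C$ in a normal form of Noether–Fano type.

**Lemma 3.3.** *For each $c\in C$ there is a model $Y$, isomorphic to $\mathbb P^2$ or to some $\Sigma_n$, on which*
$$c=-\nu K_Y+\beta f-\sum_{p\in\mathcal B(Y)}m_pe_p,\qquad \nu>0,\quad\beta\ge0,\quad0\le m_p\le\nu.$$
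*Here $f$ is a ruling of $Y$ if $Y\simeq\Sigma_n$. If $Y\simeq\mathbb P^2$, then $\beta=0$ and that term is omitted.*

*Proof.* By Lemma 3.2, we can choose a ruling $f$ that minimizes $c\cdot f$ among all rulings. Put $2\nu=c\cdot f>0$, and let $Y\simeq\Sigma_n$ be a model carrying $f$.

Suppose some multiplicity of $c$ exceeds $\nu$. By (3.1), $m_p>\nu$ for some $p\in Y(\mathbb F)$. The elementary transformation at $p$ gives another Hirzebruch model with the same ruling. It replaces $e_p$ by $f-e_p$, and hence $m_p$ by $2\nu-m_p<\nu$. All other multiplicities are unchanged. Only finitely many multiplicities are nonzero, so after finitely many steps all of them are at most $\nu$.

The class $c_Y+\nu K_Y$ is orthogonal to $f$, so it equals $\beta f$ for some $\beta\in\mathbb R$. If $\beta\ge0$ we are done. Suppose $\beta<0$, and let $\sigma$ be the class of a section with $\sigma^2=-n$. Then
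$$0\le c\cdot\sigma=(2-n)\nu+\beta.\tag{3.3}$$
This excludes $n\ge2$. If $n=0$, then $\sigma$ is a ruling with $c\cdot\sigma<2\nu$, contrary to the choice of $f$. So $n=1$.

Contract the negative section. We obtain a plane with line class $\ell=\sigma+f$, and $a:=c\cdot\ell=3\nu+\beta$. For each rational point $p$ of this plane, $\ell-e_p$ is a ruling, so $a-m_p\ge2\nu$. Thus
$$m_p\le\nu+\beta<a/3.$$
By (3.1), the same bound holds at all levels. This plane has the required properties, with $a/3$ in place of $\nu$. ∎

**Proposition 3.4.** *The group $G$ acts cocompactly on $X_0=X\setminus\bigcup_\xi U_\xi$.*

*Proof.* Let $C_0$ be the set of $c\in C$ with $c\cdot\xi\ge1/4$ for every cusp $\xi$. By (3.2) and the density of $C$, each point of $X_0$ is within distance $\log2$ of $C_0$. Since $X_0$ is closed, Lemma 3.1 shows that it suffices to prove that $C_0$ is bounded modulo $G$.

Write $c\in C_0$ as in Lemma 3.3, and put $N=K_Y^2\in\{8,9\}$. Then
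$$1=c^2=N\nu^2+4\nu\beta-\sum m_p^2,\qquad \kappa(c)=N\nu+2\beta-\sum m_p.$$
Combining these gives the key identity
$$1=\nu\,\kappa(c)+2\nu\beta+\sum m_p(\nu-m_p),\tag{3.4}$$
in which every term on the right is nonnegative.

If $Y\simeq\Sigma_n$, then $2\nu=c\cdot f\ge1/4$. Hence $\beta\le4$ by (3.4). The inequality (3.3), which holds for either sign of $\beta$, gives $n\le2+\beta/\nu\le34$.

After translating $c$ by $G$, we may therefore assume that $Y$ belongs to a fixed finite set of models. A bound on $\nu$ then bounds the intersection of $c$ with a fixed ample class on $Y$, and so bounds $\operatorname{dist}(e_0,c)$. It remains to bound $\nu$.

Suppose there is a sequence of such classes $c$, all with the same $Y$, along which $\nu\to\infty$. Put $T=\{p:m_p>\nu/2\}$. From (3.4),
$$\kappa(c)\le\frac1\nu,\qquad2\beta\le\frac1\nu,\qquad\sum_{p\in T}(\nu-m_p)+\sum_{p\notin T}m_p\le\frac2\nu.\tag{3.5}$$
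The formula for $\kappa(c)$ then gives $\big|N-|T|\big|\,\nu\le4/\nu$. So $|T|=N$ once $\nu>2$.

By (3.1), $T$ contains every ancestor of each of its points. There are finitely many such subsets of $\mathcal B(Y)$ with $N$ elements. Passing to a subsequence, we may assume that $T$ is constant.

Let $S\to Y$ be the blow-up of $T$. Then $K_S^2=0$. The projections of $c/\nu$ to $\mathrm{Pic}(S)\otimes\mathbb R$ are nef. By (3.5), they converge to
$$\xi=-K_Y-\sum_{p\in T}e_p=-K_S.$$
So $\xi$ is nef, and it is a Halphen class. But
$$c\cdot\xi=\kappa(c)+\sum_{p\notin T}m_p\le\frac3\nu\longrightarrow0.$$
This contradicts $c\in C_0$. ∎

### 3.4. Stabilizers of cusps

**Lemma 3.5.** *The rulings form one $G$-orbit. The stabilizer of the ruling $x=\mathrm{const}$ is $J_q$. This group is infinite, finitely generated and residually finite.*

*Proof.* Elementary transformations at rational points turn any $\Sigma_n$ into $\Sigma_1$ without changing the ruling. The surface $\Sigma_1$ has only one ruling. This proves transitivity.

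Put $R=\mathbb F[x,(x^q-x)^{-1}]$. This ring is Euclidean. Its units are generated by $\mathbb F^*$ and the $x-a$ with $a\in\mathbb F$, and they span $R$ additively. Hence $\mathrm{PGL}_2(R)$ is generated by $\mathrm{PGL}_2(\mathbb F)$ and the maps $(x,(x-a)y)$.

On $\mathbb P^1\times\mathbb P^1$, each map $(x,(x-a)y)$ is a composition of two elementary transformations at rational points. So $J_q$ is an infinite finitely generated subgroup of the stabilizer. It has a linear subgroup of finite index, so it is residually finite.

Conversely, an element of the stabilizer preserves the pencil $x=\mathrm{const}$. After composing with an element of $\mathrm{PGL}_2(\mathbb F)$ acting on $x$, it has the form $(x,M(x)\cdot y)$, where $M$ is a matrix over $\mathbb F[x]$ with coprime entries. This map has a base point over each root of $\det M$. Its base points are rational, so $\det M\in R^*$. ∎

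**Lemma 3.6.** *The stabilizer of a Halphen class $\xi=-K_S$ is $\mathrm{Aut}(S)$. It is virtually $\mathbb Z^r$ for some $r\le8$.*

*Proof.* Clearly $\mathrm{Aut}(S)$ fixes $\xi$. Conversely, let $g$ fix $\xi$. Then $g$ preserves the linear form $\psi(c)=\kappa(c)-\xi\cdot c$. This form vanishes on $\mathrm{Pic}(S)$ and equals $1$ on $e_p$ for every $p\in\mathcal B(S)$.

Let $A$ be very ample on $S$. Then $gA$ is nef and $\psi(gA)=0$, so all its multiplicities over $S$ vanish. The same holds for $g^{-1}A$. Thus neither $g$ nor $g^{-1}$ has a base point on $S$, and $g\in\mathrm{Aut}(S)$.

The kernel of the action on $\mathrm{Pic}(S)$ fixes a point of $\mathbb H$, so it is finite by Lemma 3.1. The image fixes an isotropic vector of the lattice $\mathrm{Pic}(S)\simeq\mathbb Z^{1,9}$. The full stabilizer of that vector in the orthogonal group of the lattice is virtually $\mathbb Z^8$. Finally, an extension of a virtually $\mathbb Z^r$ group with finite kernel is again virtually $\mathbb Z^r$. ∎

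### 3.5. Proof of Theorem B

We recall the dynamical criterion for relative hyperbolicity. Let a countable group act properly on a proper hyperbolic geodesic space, with a limit set $\Lambda$ of at least three points. Then it acts on $\Lambda$ as a convergence group, $\Lambda$ is perfect, and no conical limit point is parabolic [Bo].

A point $\eta\in\Lambda$ is *conical* if a geodesic ray to $\eta$ returns to a fixed bounded neighbourhood of an orbit at arbitrarily large times. It is *bounded parabolic* if its stabilizer is infinite, contains no loxodromic element, and acts cocompactly on $\Lambda\setminus\{\eta\}$.

Suppose that every point of $\Lambda$ is conical or bounded parabolic, and that there are finitely many orbits of parabolic points. Then the group is hyperbolic relative to the stabilizers of representatives of these orbits. In particular, it is generated by those stabilizers and a finite set. See [Hr, Theorem 1.1 and §3, (RH-1) and (RH-6)].

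We apply this to the action of $G$ on $X$, which is proper by Lemma 3.1. Points of $\Lambda$ are isotropic rays $[\eta]$. Since a cusp $\xi$ is primitive, $\xi$ and $[\xi]$ have the same stabilizer.

*Step 1: a cusp $\xi$ with infinite stabilizer lies in $\Lambda$.* Take distinct elements $g_i$ fixing $\xi$. A subsequence of $g_ie_0$ converges to some $[\eta]\in\Lambda$. Since $g_ie_0\cdot\xi$ is constant, $\eta\cdot\xi=0$. So $[\eta]=[\xi]$.

In particular, $\Lambda$ contains the $q^2+q+1$ rays $[e_0-e_p]$ with $p\in\mathbb P^2(\mathbb F)$. So it has at least three points.

*Step 2: a point $[\eta]\in\Lambda$ that is not a cusp is conical.* Normalize so that $\eta\cdot e_0=1$. The ray from $e_0$ to $[\eta]$ is
$$\gamma(\tau)=\exp(-\tau)\,e_0+\sinh(\tau)\,\eta.$$
For each cusp $\xi$ we have $\gamma(\tau)\cdot\xi\to\infty$. So no tail of $\gamma$ lies in a single $U_\xi$. The $U_\xi$ are open and disjoint, so by connectedness every tail meets $X_0$. By Proposition 3.4, $[\eta]$ is conical.

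*Step 3: a cusp $[\xi]\in\Lambda$ is bounded parabolic.* Let $P$ be its stabilizer, and put
$$O_\xi=\{c\in X:c\cdot\xi=1/2\}.$$
By Lemma 3.2, $O_\xi\subset X_0$. Choose a compact set $K$ with $X_0\subset GK$. By Lemma 3.2, only finitely many cusps $\xi'\in G\xi$ satisfy $O_{\xi'}\cap K\ne\emptyset$. Call them $g_1^{-1}\xi,\dots,g_r^{-1}\xi$.

If $O_\xi$ meets $gK$, then $g^{-1}\xi=g_i^{-1}\xi$ for some $i$, so $g\in Pg_i$. Thus $P$ acts cocompactly on $O_\xi$.

Represent each point of $\Lambda\setminus\{[\xi]\}$ by the vector $\eta$ with $\eta\cdot\xi=1/2$. The point $\xi+\eta$ lies on the geodesic joining $[\xi]$ and $[\eta]$. That geodesic is contained in $X$, so $\xi+\eta\in O_\xi$.

The map $[\eta]\mapsto\xi+\eta$ is a $P$-equivariant homeomorphism onto the closed set $\{c\in O_\xi:[c-\xi]\in\Lambda\}$. Hence $P$ acts cocompactly on $\Lambda\setminus\{[\xi]\}$. That space is not compact, because $\Lambda$ is perfect. So $P$ is infinite.

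An element of $P$ that fixes a second point $[\eta]$ fixes $\xi+\eta\in X$, and so has finite order. Thus $P$ contains no loxodromic element, and $[\xi]$ is bounded parabolic.

*Conclusion.* The parabolic points are exactly the cusps with infinite stabilizer. For each of them, $O_\xi$ is nonempty and has a translate meeting $K$. By Lemma 3.2, they form finitely many orbits.

The criterion applies, and Lemmas 3.5 and 3.6 identify the peripheral subgroups. These are finitely generated, so $G$ is finitely generated. ∎

## 4. The plane over an arbitrary field

Reduction to finite fields is a standard device for birational maps; see [Co1] and [Ur]. We need the following form.

**Lemma 4.1.** *Let $\Delta\subset\mathrm{Cr}_2(k)$ be finitely generated and $S\subset\Delta$ finite. For some $q$, there is a homomorphism $\Delta\to G_q$ that is injective on $S$.*

*Proof.* Let $W$ be a finite symmetric generating set containing $S$. List the following nonzero rational functions:

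- the two coordinates of each $g\in W$;
- the Jacobian determinant of each $g\in W$;
- one nonzero coordinate of $g-h$, for each pair $g\ne h$ in $S$.

Write each as a quotient of polynomials. Let $A\subset k$ be the subring generated by all the nonzero coefficients and their inverses. Choose a maximal ideal $\mathfrak m\subset A$. The field $E=A/\mathfrak m$ is finite.

Let $\mathcal O\subset k(x,y)$ be the localization of $A[x,y]$ at $\mathfrak m[x,y]$. Its residue field is $E(x,y)$, and all the listed functions are units of $\mathcal O$.

Reduction commutes with partial derivatives. So for $g\in W$ the reduced coordinates have nonzero Jacobian, and hence are algebraically independent over $E$. It follows that $Q\circ g$ is a unit of $\mathcal O$ whenever $Q\in A[x,y]\setminus\mathfrak m[x,y]$. Thus $g^*\mathcal O\subset\mathcal O$.

Since $W$ is symmetric, $\Delta$ acts on $\mathcal O$ by $A$-algebra automorphisms, and therefore on its residue field. This gives a homomorphism $\Delta\to\mathrm{Cr}_2(E)$, injective on $S$ by construction. The images of the finitely many generators become split over a finite extension $\mathbb F_q$ of $E$. ∎

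*Proof of Theorem C.* A group is *fully residually hyperbolic* if each finite subset injects into some hyperbolic quotient. Residually finite groups have this property.

Osin's Dehn filling theorem gives the following [Os, Corollary 1.6]: a finitely generated group that is hyperbolic relative to fully residually hyperbolic subgroups is itself fully residually hyperbolic.

By Theorem B and Lemmas 3.5 and 3.6, this applies to $G_q$. Compose a suitable hyperbolic quotient of $G_q$ with the homomorphism of Lemma 4.1. ∎

*Proof of Corollary 1.2.* For $n\le2$, apply Theorem C. For $n\ge3$, apply Corollary 1.1(2). A nontrivial image of $\Pi$ in $\mathrm{Cr}_2(k)$ would map nontrivially to a hyperbolic group by Theorem C. This contradicts Theorem A. ∎

**Remark 4.2.** By Lemma 4.1, Question 1 for the plane has a positive answer over all fields if and only if all the finitely generated groups $G_q$ are residually finite. By Theorem C, any counterexample in the plane would produce a hyperbolic group that is not residually finite. Such groups were first constructed only recently [OAI].

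## 5. A complement on the dynamical length

Let $k$ be algebraically closed. The *length* $\operatorname{lgth}(g)$ of a nonlinear $g\in\mathrm{Cr}_2(k)$ is the least number of Jonquières transformations whose product is $g$. The *dynamical length* is $\lim_n\operatorname{lgth}(g^n)/n$.

Blanc and Furter show that it vanishes for algebraic elements and Jonquières twists, and is positive for Halphen twists and regularizable loxodromic maps. For the other loxodromic maps they obtain positivity only in examples [BF, Figure 1]. The geometry of rulings settles the remaining case.

**Proposition 5.1.** *Every loxodromic $g\in\mathrm{Cr}_2(k)$ has positive dynamical length.*

*Proof.* Work in the hyperbolic space of the full Picard–Manin space. There $g$ translates a geodesic $\gamma$ by $\log\lambda>0$, where $\lambda$ is its dynamical degree [Ca]. Choose $R$ such that $\gamma$ lies within distance $R$ of $\{g^ne_0:n\in\mathbb Z\}$.

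For a ruling $\xi$ we have $\xi\cdot g^ne_0\ge1$ for all $n$. By (3.2), $\xi\cdot\gamma(\tau)\ge\exp(-R)$ for all $\tau$. We can therefore write
$$\xi=\mu_\xi\big(\gamma(\tau_\xi)+w_\xi\big),\qquad \mu_\xi\ge\exp(-R),\quad w_\xi^2=-1,$$
with $w_\xi$ orthogonal to the plane spanned by $\gamma$. For two rulings this gives
$$\xi\cdot\xi'\ge\exp(-2R)\big(\cosh(\tau_\xi-\tau_{\xi'})-1\big).$$
So $\xi\cdot\xi'\le1$ implies $|\tau_\xi-\tau_{\xi'}|\le D$, for a constant $D>0$ depending only on $g$.

Write $g^n=\varphi_1\cdots\varphi_\ell$, where $\varphi_i$ sends the pencil of lines through $p_i$ to a pencil of lines. Fix a point $p_0\in\mathbb P^2$. Put
$$\xi_i=\varphi_1\cdots\varphi_i(e_0-e_{p_i})\quad(0\le i\le\ell),\qquad\xi_{\ell+1}=g^n\xi_0.$$
The classes $\xi_i$ and $\xi_{i+1}$ are images of two pencils of lines under the same map $\varphi_1\cdots\varphi_i$. So $\xi_i\cdot\xi_{i+1}\le1$. Hence
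$$n\log\lambda=|\tau_{\xi_{\ell+1}}-\tau_{\xi_0}|\le(\ell+1)D,$$
and the dynamical length is at least $(\log\lambda)/D$. ∎

## References

[Ba] G. Baumslag, *A finitely presented metabelian group with a free abelian derived group of infinite rank*, Proc. Amer. Math. Soc. 35 (1972).

[BF] J. Blanc, J.-P. Furter, *Length in the Cremona group*, Ann. H. Lebesgue 2 (2019); arXiv:1803.05896.

[BL] H. Bass, A. Lubotzky, *Automorphisms of groups and of schemes of finite type*, Israel J. Math. 44 (1983).

[Bo] B. H. Bowditch, *Convergence groups and configuration spaces*, in Geometric Group Theory Down Under, de Gruyter, 1999.

[Ca] S. Cantat, *Sur les groupes de transformations birationnelles des surfaces*, Ann. of Math. 174 (2011).

[Co1] Y. Cornulier, *Sofic profile and computability of Cremona groups*, Michigan Math. J. 62 (2013); arXiv:1305.0993.

[Co2] Y. Cornulier, *Nonlinearity of some subgroups of the planar Cremona group*, arXiv:1701.00275.

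[Co3] Y. Cornulier, *Regularization of birational actions of FW groups*, normalesup.org/~cornulier/FWreg.pdf.

[GLU] A. Genevois, A. Lonjou, C. Urech, *Cremona groups over finite fields, Neretin groups, and non-positively curved cube complexes*, arXiv:2110.14605.

[Hr] G. C. Hruska, *Relative hyperbolicity and relative quasiconvexity for countable groups*, Algebr. Geom. Topol. 10 (2010); arXiv:0801.4596.

[Lo1] A. Lonjou, *Pavage de Voronoï associé au groupe de Cremona*, Publ. Mat. 63 (2019).

[Lo2] A. Lonjou, *Sur l'hyperbolicité de graphes associés au groupe de Cremona*, Épijournal Géom. Algébrique 3 (2019); arXiv:1802.02910.

[OAI] OpenAI, *A torsion-free hyperbolic group that is not residually finite*, preprint, September 2026, github.com/openai/math.

[Os] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007); arXiv:math/0510195.

[Ur] C. Urech, *Simple groups of birational transformations in dimension two*, Comment. Math. Helv. 95 (2020); arXiv:1802.09258.
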